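\documentclass{article}

\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{fact}[theo]{Fact}

\DeclareMathOperator{\crn}{cr}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\first}{first}
\DeclareMathOperator{\last}{last}
\newcommand{\CT}{\mathcal T}
\newcommand{\CS}{\mathcal S}
\newcommand{\CR}{\mathcal R}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\renewcommand{\labelitemi}{--}

\begin{document}
\title{\large\bfseries Computing Crossing Numbers in Single-Exponential Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic algorithm that, for a graph of size $n$ and an integer
$k$, runs in time $2^{O(k)}\cdot n$ and either finds a drawing of the graph in
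the plane with at most $k$ crossings or reports that there is none. This proves
a conjecture of Grohe and improves the best previous bound,
$2^{O(k\log k)}\cdot n$.
\end{abstract}

\section{Introduction}
A graph can be tested for planarity in linear time \cite{ht74}, whereas it is
NP-complete to decide whether it can be drawn in the plane with at most $k$
crossings if $k$ is part of the input \cite{gj83}. The least such $k$ is the
\emph{crossing number} of the graph. Grohe \cite{gro04} proved that the problem
is fixed-parameter tractable by solving it in time $f(k)\cdot n^2$, where $f$ is
at least doubly exponential. In the published version of his paper he
conjectured that time $2^{O(k)}\cdot n$ suffices. Kawarabayashi and Reed
\cite{kr07} outlined an algorithm that is linear in $n$, again with a tower of
exponentials in $k$. Colin de Verdi\`ere and Magnard \cite{cm21} achieved
$2^{k^{O(1)}}\cdot n^2$, by a method that extends to many variants of the problem
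\cite{ch25}. The fastest algorithm so far is due to Lokshtanov, Panolan, Saurabh,
Sharma, Xue, and Zehavi \cite{lpssxz25} and takes time $2^{O(k\log k)}\cdot n$.
We prove Grohe's conjecture: \emph{in deterministic time $2^{O(k)}\cdot n$ one
can decide whether the crossing number is at most $k$ and, if so, compute an
optimal drawing} (Theorem~\ref{theo:main}).

It is instructive to see where the factor $\log k$ comes from. The earlier
algorithms first reduce the tree-width of the input and then work on a
tree-decomposition. For width $w$, the best bound known for the second step is
$(k+w)^{O(k+w)}\cdot n$ \cite{cm21,lpssxz25}, essentially because one has to
remember in which order the vertices of a separator appear around a partial
drawing. For many problems on plane graphs such a factorial can be avoided, since
the embedding dictates the order \cite{dpbf10}. In our problem, however, the
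drawing is the unknown. There is a second obstacle as well. The algorithm of
\cite{lpssxz25} relies on the planarization algorithm of Jansen, Lokshtanov, and
Saurabh \cite{jls14}, which itself takes time $2^{O(k\log k)}\cdot n$.

We deal with the first obstacle as follows. If the names of the vertices are
erased, then the boundary of a partial drawing is a plane graph with $O(k+w)$
edges, and there are only $2^{O(k+w)}$ of those. To restore the names, we add to
the picture a subtree of the input graph that connects the separator. The picture
remains small, and it determines the names up to an automorphism of the tree. So
we need trees with few automorphisms. We show that a 3-connected graph of
crossing number at most $k$ has a spanning tree in which the product of
$\deg(v)!$ over all vertices $v$ of degree greater than $6$ is $2^{O(k)}$. For
the second obstacle, we do without grids and irrelevant vertices. We cut the
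graph into overlapping slabs of tree-width $O(k)$ whose optimal drawings can be
glued together. The slabs are read off a drawing of a topological minor with half
as many vertices, which is computed recursively.

Several ingredients are adapted from earlier work. The division into two phases
and the use of forbidden edges go back to Grohe \cite{gro04}. The slabs are an
instance of Baker's shifting technique \cite{bak94}, and recursion by contracting
a matching is Bodlaender's \cite{bod96}. Our gluing lemma
(Lemma~\ref{lem:glue}) is a relative of a planarity criterion of Jansen and
W{\l}odarczyk \cite{jw22}, which uses three nested connected separators.
Lemma~\ref{lem:fans} is a planar version of the sparse embeddings of Colin de
Verdi\`ere and Magnard \cite{cm21}, and dynamic programming over partial face
boundaries is familiar from the genus problem \cite{kmr08}. Finally, spanning
trees of small degree in 3-connected graphs on surfaces have been studied since
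Barnette \cite{bar66}, among other means through the theorem of Win that we use
too; see \cite{ell96}.

We have made no attempt to optimize the constant in the exponent, and it is very
large.

\section{Preliminaries}
Graphs are finite and undirected. Parallel edges are allowed, and loops are
excluded unless we say otherwise. We write $V^G$ and $E^G$ for the sets of
vertices and edges of $G$, $|G|:=|V^G|+|E^G|$ for its size, and $\omega(G)$ for
the number of its components. A set $A\subseteq V^G$ is \emph{connected} if it is
non-empty and the induced subgraph $G[A]$ is connected. In this case $G/A$ arises
by contracting $A$ to one vertex, deleting loops and keeping parallel edges. An
$r$-connected graph has more than $r$ vertices. Logarithms are binary, and running
times refer to the usual RAM model.

\subsection{Drawings and Planarizations}
Let $F\subseteq E^G$ be a set of \emph{forbidden} edges. A \emph{crossing graph}
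of $(G,F)$ is obtained by inserting an even number of subdivision vertices into
edges of $E^G\setminus F$ and identifying them in pairs, where the two vertices of
a pair lie on different edges of $G$. The resulting vertices of degree $4$ are the
\emph{crossings}. Every edge of $G$ becomes a path, whose edges we call its
\emph{segments}. A \emph{planarization} is a planar crossing graph. We let
$\crn(G,F)$ be the least number of crossings of a planarization of $(G,F)$, or
$\infty$ if there is none, and we let $\crn(G):=\crn(G,\emptyset)$. For a subgraph
$G'$ we abbreviate $(G',F\cap E^{G'})$ by $(G',F)$.

The following facts are standard (see \cite{sch18}). The number $\crn(G,F)$ is the
least number of crossings in a drawing of $G$ in which no edge of $F$ is crossed.
Every plane embedding of an optimal planarization is such a drawing, and in it no
two edges cross twice and no two adjacent edges cross. A planarization of $G$
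restricts to a planarization of any subgraph, and $\crn(G')\le\crn(G)$ whenever
$G$ contains a subdivision of $G'$. The union of optimal planarizations of the
blocks of $G$ is an optimal planarization of $G$.

If $\crn(G)\le k$, then $G$ and all its minors embed in the sphere with $k$
handles. Thus Euler's formula gives:

\begin{fact}\label{fact:euler}
If $\crn(G)\le k$, then a simple minor of $G$ with $n$ vertices has at most
$3n+6k$ edges, and at most $2n+4k$ edges if it is bipartite.
\end{fact}

\subsection{Rotation Systems}
Every edge has two \emph{darts}, one at each endpoint, and $\alpha$ denotes the
involution that exchanges them. A \emph{rotation system} is a permutation $\sigma$
of the darts that has one cycle for each vertex, consisting of the darts at this
vertex. Its \emph{faces} are the cycles of $\alpha\sigma$, where $\sigma$ is
applied first. If a connected graph with $n\ge2$ vertices and $m$ edges has a
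rotation system with $f$ faces, then
\begin{equation}\label{eq:euler}
n-m+f\le 2,
\end{equation}
with equality exactly if the rotation system is that of an embedding in the
sphere. By Whitney's theorem, a simple 3-connected planar graph has only one such
rotation system, up to reversal. We refer to \cite{mt01} for both statements.

\begin{fact}[cf.\ Tur\'an \cite{tur84}]\label{fact:maps}
In time $2^{O(N)}$ one can compute a list that contains, up to isomorphism, the
rotation systems of all plane graphs with at most $N$ edges and no isolated
vertices. Here loops are allowed.
\end{fact}

Indeed, walk around a spanning tree of each component, writing one kind of bracket
for the two sides of a tree edge and another kind for the two darts of any other
edge. The resulting words have total length at most $2N$ and determine the
rotation system.

\subsection{Tree-Width and Branch Decompositions}
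We write $\tw(G)$ for the tree-width of $G$. The \emph{layers} $L_0,L_1,\ldots$ of
a plane graph are defined by letting $L_i$ be the set of vertices on the outer
face after $L_0,\ldots,L_{i-1}$ have been deleted. They can be computed in linear
time \cite{bak94}.

\begin{theo}[see Bodlaender \cite{bod98}]\label{theo:outer}
Any $d\ge1$ consecutive layers of a plane graph induce a subgraph of tree-width at
most $3d-1$.
\end{theo}

\begin{theo}[Korhonen \cite{kor21}]\label{theo:kor}
Given $w$ and a graph $G$ with $\tw(G)\le w$, a tree-decomposition of $G$ of width
at most $2w+1$ with $O(|G|)$ nodes can be computed in time $2^{O(w)}\cdot|G|$.
\end{theo}

A \emph{branch decomposition} of $G$ is a rooted binary tree whose leaves are the
edges of $G$. For a node $t$ we let $E_t$ be the set of leaves below $t$, and
$X_t$ the set of vertices incident with both $E_t$ and $E^G\setminus E_t$. The
children of an inner node $t$ are denoted by $t_1,t_2$, and we let
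$Y_t:=X_{t_1}\cup X_{t_2}$. Note that $X_t\subseteq Y_t$. A tree-decomposition of
width $w$ with $O(|G|)$ nodes yields, in time $w^{O(1)}\cdot|G|$, a branch
decomposition in which every $Y_t$ is contained in a known bag. To obtain it, hang
each edge as a leaf below a bag containing its endpoints, discard subtrees without
such leaves, and make the tree binary by duplicating bags and suppressing nodes
with one child.

A \emph{torso} of a tree-decomposition is the simple graph on a bag in which two
vertices are adjacent if they are adjacent in $G$ or both belong to one
neighboring bag. We use Tutte's decomposition into 3-connected components in the
following form.

\begin{theo}[Hopcroft, Tarjan \cite{ht73}; see also \cite{gm01}]\label{theo:tutte}
For a 2-connected graph $G$ one can compute in linear time a tree-decomposition in
which neighboring bags share exactly two vertices and every torso is a cycle or
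3-connected. The torsos have total size $O(|G|)$. For every torso $J$, the graph
$G$ contains a subdivision of $J$ in which each vertex of $J$ represents itself.
\end{theo}

\subsection{Spanning Trees}
Our trees of small degree come from the following sufficient condition.

\begin{theo}[Win \cite{win89}]\label{theo:win}
Let $d\ge1$ be an integer and $G$ a connected graph with $\omega(G-S)\le d|S|+2$
for all $S\subseteq V^G$. Then $G$ has a spanning tree of maximum degree at most
$d+2$.
\end{theo}

\section{The Algorithm}
As in \cite{gro04}, we consider a \emph{generalized crossing number problem} with
forbidden edges:

\begin{center}
\fbox{\begin{tabular}{rp{11cm}}
\textit{Input:}&A graph $G$, a set $F\subseteq E^G$, and an integer $k\ge0$.\\
\textit{Problem:}&Compute an optimal planarization of $(G,F)$ if $\crn(G,F)\le k$,
and reject otherwise.
\end{tabular}}
\end{center}

\begin{theo}\label{theo:main}
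There is a deterministic algorithm that solves the generalized crossing number
problem in time $2^{O(k)}\cdot|G|$.
\end{theo}

The case $k=0$ is planarity testing, so let $k\ge1$ from now on. All constants
hidden in the $O$-notation are absolute. Phase~I reduces the theorem to the
following proposition, which is proved in Phase~II.

\begin{prop}\label{prop:tw}
Given an upper bound $w$ on $\tw(G)$, the generalized crossing number problem can
be solved in time $2^{O(k+w)}\cdot|G|$.
\end{prop}

\subsection*{Phase I}
By a \emph{tree-partition} of a connected graph $G$ we mean a tree $\CT$ whose
nodes, called \emph{parts}, are \emph{connected} sets that partition $V^G$, such
that two parts are adjacent in $\CT$ exactly if some edge of $G$ joins them. For a
subtree $\CS$ of $\CT$, let $G[\CS]$ be the subgraph induced by the union of its
parts. We say that $\CT$ is \emph{$\beta$-thin} if
\[
\tw(G[\CS])+1\le\beta\cdot(\operatorname{diam}(\CS)+k)
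\qquad\text{for every subtree $\CS$ of $\CT$.}
\]
We first show how to use a thin tree-partition, and then how to find one. We
require the parts to be connected because planarity can then be checked locally.

\begin{lem}\label{lem:glue}
Let $Q$ be a connected graph whose vertex set is partitioned into connected sets
$A,S,B$ with no edge between $A$ and $B$. If $Q/A$ and $Q/B$ are planar, then so
is $Q$.
\end{lem}

\begin{proof}
Take a counterexample with $|V^Q|$ minimum and, subject to this, with $|S|$
minimum. Let $H$ arise from $Q$ by contracting $A$ and $B$ to vertices $a$ and
$b$. We claim that $H$ is 3-connected. Suppose that $U$ is a minimal separating
set of $H$ with $|U|\le2$. As $S$ is connected and contains neighbors of both $a$
and $b$, we have $U\not\subseteq\{a,b\}$. Up to symmetry there are two cases.

Suppose first that $U=\{a,s\}$ with $s\in S$. Let $K\subseteq S$ be the vertex set
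of a component of $H-U$ that does not contain $b$. By the minimality of $U$, the
set $A\cup K$ is connected. The set $S\setminus K$ is connected, because $s$ is
its only vertex with a neighbor in $K$. Moreover, there is no edge between $K$ and
$B$, and $Q/(A\cup K)$ is a minor of $Q/A$. So the partition $A\cup K$,
$S\setminus K$, $B$ contradicts the minimality of $|S|$.

Suppose next that $U\subseteq S$. Then $U$ is a minimal separating set of $Q$.
Write $Q$ as the union of two proper induced subgraphs $Q_1,Q_2$ whose common
vertices are those of $U$. Let $Q_i^+$ be $Q_i$, with an additional edge between
the vertices of $U$ if $|U|=2$. Since $Q$ is not planar, one of these graphs is
not planar, say $Q_1^+$. Each of $A,B$ lies in $Q_1-U$ or in $Q_2-U$. If $A$ lay
in $Q_2-U$, then $Q_1^+$ would be a minor of $Q/A$. Hence $A$, and likewise $B$,
lies in $Q_1-U$. Now $S\cap V^{Q_1}$ is connected in $Q_1^+$, and $Q_1^+/A$ and
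$Q_1^+/B$ are minors of $Q/A$ and $Q/B$. Thus $Q_1^+$ is a smaller counterexample.

So there is no such $U$. In particular $|S|\ge2$, and the claim follows.

Embed $Q/B$ and $Q/A$ in spheres. In $Q/B$, both $A$ and its complement are
connected. Hence there is a disk $D$ that contains $Q[A]$ and no other vertex, and
whose boundary crosses each edge leaving $A$ once and meets nothing else.
Shrinking $D$ to a point gives an embedding of $H$, and contracting $B$ in the
embedding of $Q/A$ gives another. In either of them, the edges from $a$ to one
neighbor $s$ are consecutive around $a$, since otherwise $\{a,s\}$ would separate
two other neighbors of $a$. By Whitney's theorem, the neighbors of $a$ have the
same cyclic order in both embeddings, up to reversal. After reflecting the
embedding of $Q/A$ and renaming parallel edges in it, if necessary, the edges at
$a$ therefore have the same cyclic order in both. Replacing a small disk around
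$a$ in the embedding of $Q/A$ by $D$, we obtain an embedding of $Q$, a
contradiction.
\end{proof}

For a subtree $\CS$ of a tree-partition of $Q$, let $Q_\CS$ arise from $Q$ by
contracting each component of $Q-V^{Q[\CS]}$ to a single vertex.

\begin{cor}\label{cor:glue}
Let $\CT$ be a tree-partition of $Q$ with at least two parts. If $Q_\CS$ is planar
for every subtree $\CS$ with exactly two parts, then $Q$ is planar.
\end{cor}

\begin{proof}
We show by induction that $Q_\CS$ is planar for all larger subtrees, including
$\CS=\CT$. If $\CS$ has at least three parts, it has two non-adjacent leaves
$Z,Z'$. Let $A$ consist of $Z$ and the contracted vertices of $Q_\CS$ adjacent to
$Z$, and define $B$ in the same way from $Z'$. The remaining vertices of $Q_\CS$
form a connected set, and we have $Q_\CS/A=Q_{\CS-Z}$ and $Q_\CS/B=Q_{\CS-Z'}$. So
Lemma~\ref{lem:glue} applies.
\end{proof}

\begin{lem}\label{lem:slabs}
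Let $\beta$ be a constant. If a $\beta$-thin tree-partition $\CT$ of $G$ is given,
then the generalized crossing number problem can be solved in time
$2^{O(k)}\cdot|G|$.
\end{lem}

\begin{proof}
Choose a root of $\CT$. The \emph{level} of a part, and of each of its vertices,
is its distance from the root. Let $p:=3(2k+1)$. For $0\le j\le2k$, let $F_j$
consist of $F$ and all edges whose two endpoints have their levels in
$\{i-1,i,i+1\}$ for some integer $i\equiv3j+1\pmod p$. The $2k+1$ sets
$F_j\setminus F$ are pairwise disjoint, and $k$ crossings involve at most $2k$
edges. Hence $\crn(G,F)=\min_j\crn(G,F_j)$ if $\crn(G,F)\le k$, and it suffices to
solve the problem for each $(G,F_j)$.

Fix $j$, and call the integers $i\equiv3j+1\pmod p$ the \emph{cut levels}. For a
cut level $i$, possibly negative, the \emph{slab} $G_i$ is the subgraph induced by
the levels $i-1,\ldots,i+p+1$. We claim that
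\begin{equation}\label{eq:sum}
\crn(G,F_j)=\sum_i\crn(G_i,F_j).
\end{equation}
An edge that belongs to two slabs lies in $F_j$. So restricting a planarization of
$(G,F_j)$ to the slabs proves ``$\ge$''.

For the converse, let planarizations of all $(G_i,F_j)$ be given. Delete from
$\CT$ the parts on cut levels, and call the remaining components \emph{rooms}. The
root belongs to a room. For a room $\CR$, let $\CR^+$ be the subtree of all parts
at distance at most $2$ from $\CR$. If $\CR$ lies between the cut levels $i$ and
$i+p$, then $G[\CR^+]\subseteq G_i$, and we let $P_\CR$ be the restriction of the
planarization of $G_i$ to $G[\CR^+]$. All edges of $G[\CR^+]$ outside $G[\CR]$ are
in $F_j$, so the crossings of $P_\CR$ involve only edges of $G[\CR]$. We can
therefore introduce the crossings of all the $P_\CR$ simultaneously. This gives a
crossing graph $Q$ of $(G,F_j)$ with at most as many crossings as the given
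planarizations have together.

It remains to show that $Q$ is planar. Merging each room, together with its
crossings, into a single part turns $\CT$ into a tree-partition of $Q$. If this
has only one part, then $Q=P_\CR$ for the only room $\CR$. Otherwise, consider a
subtree $\CS$ with two parts. It consists of a room $\CR$ and a part $Z$ on a cut
level. Each component of $Q-V^{Q[\CS]}$ is attached to $Q[\CS]$ by uncrossed edges
that all start in a single part of $\CT$, and this part belongs to $\CR^+$. Thus
$Q_\CS$ arises from $P_\CR$ by contracting these parts and deleting all other
parts outside $\CR$ and $Z$. Hence $Q_\CS$ is planar, and so is $Q$ by
Corollary~\ref{cor:glue}. This proves \eqref{eq:sum}.

Every component of a slab is induced by a subtree of $\CT$ of diameter at most
$2(p+2)$, so the slabs have tree-width $O(k)$. Their total size is at most $2|G|$.
We apply Proposition~\ref{prop:tw} to every non-empty slab, and reject $(G,F_j)$
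if some slab is rejected or the sum in \eqref{eq:sum} exceeds $k$. Otherwise we
return $Q$, which is obtained by keeping those crossings whose two edges lie in
the same room.
\end{proof}

We now turn to finding a thin tree-partition. We would like to recurse on a
contraction $H$ of $G$, but contracting edges can increase the crossing number. So
we recurse on a small topological minor $G'$ of $G$ that can still be contracted
to $H$. The next lemma shows that a drawing of $G'$ is good enough.

\begin{lem}\label{lem:layers}
Let $H$ arise from a connected graph $G'$ by contracting the classes of a
partition of $V^{G'}$ into connected sets. Given this partition and a
planarization $P$ of $G'$ with at most $k$ crossings, a $31$-thin tree-partition
of $H$ can be computed in time $O(|P|)$.
\end{lem}

\begin{proof}
Let $U\subseteq V^H$ be the set of classes that contain an endpoint of a crossed
edge. Then $|U|\le4k$. In $P$, contract all segments of crossed edges and all
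edges inside classes. The result $P^*$ is a connected planar graph, and it can
also be obtained from $H$ by identifying some vertices of $U$ with each other and
deleting loops. Let $\iota:V^H\to V^{P^*}$ be the corresponding surjection.

Embed $P^*$ in the plane. Let $L_0,L_1,\ldots$ be its layers and
$P^*_i:=P^*[L_i\cup L_{i+1}\cup\cdots]$. The endpoints of an edge lie in equal or
consecutive layers. For $i\ge1$, every component $K$ of $P^*_i$ has a neighbor in
$L_{i-1}$, and $L_{i-1}$ lies in the outer face of $P^*_i$. Hence no component of
$P^*_i$ encloses another. It follows that $V^K\cap L_i$ is the vertex set of the
outer boundary of $K$ and thus connected. The same holds for $i=0$. The neighbors
of $V^K\cap L_i$ in $L_{i-1}$ all belong to one component of $P^*_{i-1}$.
Therefore the sets $V^K\cap L_i$ form a tree-partition $\CT^*$ of $P^*$.

Call a part of $\CT^*$ \emph{bad} if it meets $\iota(U)$, and \emph{good}
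otherwise. Contract all edges of $\CT^*$ that are incident with a bad part, and
replace each resulting node by the preimage under $\iota$ of the union of its
parts. We claim that this gives a tree-partition $\CT$ of $H$. Only the
connectedness of a node $Z$ of $\CT$ needs an argument. Any two vertices of $Z$
are joined by a path in $H$. Whenever this path leaves $Z$, it next returns to $Z$
along the same edge of $\CT$. This edge comes from an edge of $\CT^*$ between two
good parts. So the path leaves and re-enters $Z$ in the preimage of one good part.
This preimage is connected in $H$, and we can reroute the path through it.

A subtree $\CS$ of $\CT$ of diameter $d$ comes from a subtree $\CS^*$ of $\CT^*$
of diameter at most $d+8k$, because a path has at most $8k$ edges incident with
bad parts. The graph $H[\CS]-U$ is a subgraph of $P^*[\CS^*]$, which lies within
$d+8k+1$ consecutive layers. By Theorem~\ref{theo:outer},
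$\tw(H[\CS])+1\le3(d+8k+1)+4k\le31(d+k)$.
\end{proof}

Let $\beta_0:=31\cdot3^{22}$.

\begin{lem}\label{lem:shrink}
There is a linear time algorithm that, given a connected graph $G$ with $n>300k$
vertices, either recognizes that $\crn(G)>k$ or computes a connected graph $G'$
such that:
\begin{enumerate}
\item $G'$ has at most $n/2$ vertices and at most $n$ edges, and
$\crn(G')\le\crn(G)$.
\item From any planarization of $G'$ with at most $k$ crossings, a $\beta_0$-thin
tree-partition of $G$ can be computed in time $O(|G|)$.
\end{enumerate}
\end{lem}

\begin{proof}
Deleting parallel edges, we may assume that $G$ is simple. Consider the following
operation on a simple connected minor $H_0$ of $G$ with $n_0$ vertices; it does
nothing if $n_0=1$. Compute a maximal matching $M$. The unmatched vertices are
independent. Let $I$ be the set of those of degree at least $3$. Contract every
edge of $M$, contract every unmatched vertex outside $I$ into one of its
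neighbors, and delete parallel edges. The result $H_1$ has
$n_1=|M|+|I|\le n_0-|M|$ vertices. If $\crn(G)\le k$, then Fact~\ref{fact:euler},
applied to the edges at $I$, gives $3|I|\le2(|I|+2|M|)+4k$, and so
$n_1\le5|M|+4k$. Together the two bounds yield $6n_1\le5n_0+4k$, that is,
\begin{equation}\label{eq:shrink}
n_1-4k\le\tfrac56(n_0-4k).
\end{equation}

Let $W_1\subseteq V^{H_1}$, and let $W_0\subseteq V^{H_0}$ be its preimage. In a
tree-decomposition of $H_1[W_1]$, replace each vertex that comes from an edge of
$M$ by the two endpoints of this edge. Every vertex of $W_0$ that is still missing
has at most two neighbors in $W_0$. Their images in $H_1$ are equal or adjacent,
so they occur in a common bag, and we can attach a new bag of size at most $3$ for
the missing vertex. Thus $\tw(H_0[W_0])+1\le3(\tw(H_1[W_1])+1)$. It follows that
the preimage of a $\beta$-thin tree-partition of $H_1$ is a $3\beta$-thin
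tree-partition of $H_0$.

Starting from $G$, apply the operation $22$ times, and call the result $H$. If
$\crn(G)\le k$, then \eqref{eq:shrink} and $(5/6)^{22}<1/48$ give
$|V^H|\le n/48+4k$, and Fact~\ref{fact:euler} gives $|E^H|\le n/16+18k\le n/8$. So
we report $\crn(G)>k$ if $|E^H|>n/8$.

Otherwise we construct $G'$. If $H$ is a single vertex, let $G':=H$. If not,
regard the vertices of $H$ as connected classes of vertices of $G$. For every edge
of $H$, choose one edge of $G$ between the two classes and mark its endpoints. In
every class take a spanning tree, prune it to the minimal subtree containing the
marked vertices, and suppress the unmarked vertices of degree $2$. Let $G'$
consist of these trees and the chosen edges. Then $G$ contains a subdivision of
$G'$. In each tree at least half of the vertices are marked, so
$|V^{G'}|\le4|E^H|\le n/2$ and $|E^{G'}|\le|V^{G'}|+|E^H|\le n$. This proves (1).
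Contracting the trees turns $G'$ into $H$. So for (2) we apply
Lemma~\ref{lem:layers} and take preimages in $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main} from Proposition~\ref{prop:tw}]
Components can be treated separately, so let $G$ be connected, with $n$ vertices.
If $n\le300k$, we apply Proposition~\ref{prop:tw} with $w=300k$. Otherwise we
apply Lemma~\ref{lem:shrink} and solve the instance $(G',\emptyset,k)$
recursively. If either step rejects, then $\crn(G,F)\ge\crn(G)>k$ and we reject.
If not, we obtain a $\beta_0$-thin tree-partition of $G$ and finish with
Lemma~\ref{lem:slabs}. Apart from the single recursive call, this takes time
$2^{O(k)}\cdot|G|$. The graph at depth $i\ge1$ of the recursion has size
$O(n/2^i)$, so the total time is $2^{O(k)}\cdot|G|$ as well.
\end{proof}

\subsection*{Phase II}
We now prove Proposition~\ref{prop:tw}. Blocks can be treated separately, and
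blocks with at most two vertices are planar. So we assume that $G$ is 2-connected
and $\tw(G)\le w$.

We begin with the trees that will be used to name the vertices of a separator.

\begin{lem}\label{lem:forest}
Let $J$ be a simple 3-connected graph with $\crn(J)\le k$, and let $d\ge4$ be an
integer. Then $J$ has a spanning forest of maximum degree at most $d+2$ with at
most $\max\{1,10k/d\}$ components.
\end{lem}

\begin{proof}
We first show that every non-empty $S\subseteq V^J$ satisfies
\begin{equation}\label{eq:tough}
\omega(J-S)\le\frac d2|S|+\frac{4k}d.
\end{equation}
Let $c:=\omega(J-S)$. We may assume that $c\ge2$, so that each component of $J-S$
has three distinct neighbors in $S$. It then contains a vertex, its \emph{center},
that is joined to these three neighbors by internally disjoint paths through the
component. Hence $J$ contains a subdivision of a simple bipartite graph whose
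sides are $S$ and a set of $c$ centers of degree $3$. Draw this graph with at most
$k$ crossings and without crossings between adjacent edges. As in the
probabilistic proof of the crossing lemma, keep each center independently with
probability $q:=4/d$. A crossing involves two different centers and so survives
with probability $q^2$. Deleting one center for each surviving crossing leaves a
planar bipartite graph. If it has $c'$ centers, then $3c'\le2(c'+|S|)$, so
$c'\le2|S|$. Taking expectations, we get $qc-q^2k\le2|S|$, which is
\eqref{eq:tough}.

Now choose $U\subseteq V^J$ such that $\omega(J-U)-d|U|$ is maximum. For a
component $K$ of $J-U$ and $S\subseteq V^K$, comparing $U$ with $U\cup S$ gives
$\omega(K-S)\le d|S|+1$. By Theorem~\ref{theo:win}, $K$ has a spanning tree of
maximum degree at most $d+2$. These trees and the vertices of $U$ form a spanning
forest of $J$ with $\omega(J-U)+|U|$ components. If $U=\emptyset$, this number is
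$1$. Otherwise, comparing $U$ with $\emptyset$ gives $d|U|\le\omega(J-U)$. Then
\eqref{eq:tough} yields $\omega(J-U)\le8k/d$, and hence $|U|\le2k/d$.
\end{proof}

Let $g(\delta):=\sum_{j=7}^{\delta}\lceil\log j\rceil$. This function is
non-decreasing, vanishes for $\delta\le6$, and satisfies $g(\delta)\ge\delta-6$
and $\delta!\le720\cdot2^{g(\delta)}$. The \emph{weight} of a graph is the sum of
$g(\deg v)$ over its vertices $v$.

\begin{lem}\label{lem:light}
Every simple 3-connected graph $J$ with $\crn(J)\le k$ has a spanning tree of
weight at most $60k$.
\end{lem}

\begin{proof}
For $i\ge2$, let $D_i$ be the forest of Lemma~\ref{lem:forest} for $d=2^i$. Let
$R_2:=D_2$. In stage $i\ge3$, extend $R_{i-1}$ to a maximal forest
$R_i\subseteq R_{i-1}\cup D_i$. Then $\omega(R_i)\le\omega(D_i)$, so the process
reaches a spanning tree $T$. Stage $i$ adds at most
$\omega(R_{i-1})-1\le20k/2^i$ edges. The maximum degree of $R_2$ is at most $6$,
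and that of $R_i$ is at most $\sum_{h=2}^i(2^h+2)\le2^{i+2}$.

Number the edges of $T$ at a vertex in the order in which they were added. If
$j\ge7$, then the $j$th edge was added in a stage $i\ge3$ with $j\le2^{i+2}$, and
we charge $\lceil\log j\rceil\le i+2$ to this edge. Each edge is charged at most
twice, so the weight of $T$ is at most
\[
2\sum_{i\ge3}(i+2)\frac{20k}{2^i}=60k.\qedhere
\]
\end{proof}

If $\tw(J)\le w$, then in time $2^{O(k+w)}\cdot|J|$ we can find a spanning tree of
weight at most $60k$ or determine that there is none. This is a routine
application of the rank-based method of Bodlaender, Cygan, Kratsch, and Nederlof
\cite{bckn15}, and it is carried out in Appendix~A.

A \emph{guide} for a set $Y\subseteq V^G$ is a tree $T$ of weight at most $60k$
such that $Y\subseteq V^T\subseteq V^G$, $|V^T|\le2|Y|$, and $G$ contains a
subdivision of $T$ in which each vertex of $T$ represents itself.

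\begin{lem}\label{lem:guides}
In time $2^{O(k+w)}\cdot|G|$ we can either recognize that $\crn(G)>k$ or compute a
branch decomposition of $G$ with $|Y_t|\le2w+2$ for all inner nodes $t$, together
with a guide $T_t$ for every $Y_t$.
\end{lem}

\begin{proof}
Apply Theorem~\ref{theo:tutte}. Every torso $J$ satisfies $\tw(J)\le w$ and
$\crn(J)\le\crn(G)$. For each $J$, compute a spanning tree $T_J$ of weight at most
$60k$. For a cycle we take a path. If a 3-connected torso has no such tree, then
$\crn(G)>k$ by Lemma~\ref{lem:light}.

Compute a tree-decomposition of each torso by Theorem~\ref{theo:kor}. The two
vertices shared by neighboring torsos are adjacent in both, so they occur together
in a bag of each of the two decompositions. Linking these bags gives a
tree-decomposition of $G$ of width at most $2w+1$ in which every bag lies within
one torso. We convert it into a branch decomposition.

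For an inner node $t$, we now know a torso $J$ with $Y_t\subseteq V^J$. Let $T_t$
arise from the minimal subtree of $T_J$ containing $Y_t$ by suppressing all
vertices of degree $2$ outside $Y_t$. Then $T_t$ is a guide for $Y_t$. After
rooting $T_J$, every vertex of $T_t$ is in $Y_t$ or is the nearest common ancestor
of two vertices of $Y_t$. Such ancestors can be found in constant time after
linear preprocessing of $T_J$ \cite{ht84}, so $T_t$ can be computed in time
$w^{O(1)}$.
\end{proof}

We fix this branch decomposition and these guides, and define the partial
solutions of our dynamic program. Recall that a partial injection of a finite set
into itself splits the set into cycles and maximal paths. We call these paths
\emph{chains}; a chain may consist of a single element.

A \emph{fragment} at a node $t$ is a pair $(Q,\sigma)$ of the following kind.
\begin{itemize}
\item $Q$ arises from the graph formed by the edges of $E_t$ by inserting
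subdivision vertices into edges outside $F$ and identifying some disjoint pairs of
them, where the vertices of a pair lie on different edges. The identified pairs
are the \emph{crossings}, and the other subdivision vertices are the \emph{ports}.
The ports and the vertices of $X_t$ are called \emph{open}.
\item $\sigma$ is a partial injection on the darts of $Q$ that maps each dart in
its domain to a dart at the same vertex. It has no cycle at an open vertex. At
every other vertex, all darts form a single cycle.
\end{itemize}
The cycles of $\alpha\sigma$ are the \emph{faces} of the fragment. The chains of
$\sigma$ are its \emph{fans}, and $\first(s)$ and $\last(s)$ denote the first and
the last dart of a fan $s$. The chains of $\alpha\sigma$ start precisely at the
darts $\alpha(\first(s))$ and end precisely at the darts $\last(s)$. So there is a
permutation $\tau$ of the fans such that the chain starting at $\alpha(\first(s))$
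ends at $\last(\tau(s))$. We call this chain the \emph{run} of $s$.

A \emph{signature} at $t$ is a finite set, whose elements we also call fans, with
a permutation $\tau$ and a partition into \emph{sites}. Some sites are labeled,
bijectively, by the vertices of $X_t$, and every unlabeled site has at most two
elements. The signature of a fragment consists of its fans and the permutation
just defined, with one site for the fans at each open vertex. Note that it does
not record on which edge of $G$ a port lies. Isomorphisms of signatures preserve
$\tau$, the sites, and the labels. They can be found in polynomial time. Indeed,
the unlabeled sites define an involution of the fans, and on each orbit of the
group generated by this involution and $\tau$, an isomorphism is determined by the
image of one fan.

A \emph{joint} at an inner node $t$ consists of the following data.
\begin{itemize}
\item Disjoint signatures $\Sigma_1$ at $t_1$ and $\Sigma_2$ at $t_2$. We write
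$\tau$ for the union of their permutations.
\item A matching $\mu$ between some unlabeled sites of $\Sigma_1$ and some
unlabeled sites of $\Sigma_2$. The sites of the joint are obtained by merging
matched sites and merging sites with equal labels. Such a site is \emph{open} if
it has a label in $X_t$, or if it is unlabeled and unmatched.
\item A partial injection $\nu$ on the fans of $\Sigma_1$ and $\Sigma_2$ that
preserves the sites of the joint. It has no cycle on an open site, and every other
site forms a single cycle.
\end{itemize}
Suppose we are given fragments at $t_1$ and $t_2$ and isomorphisms of their
signatures with $\Sigma_1$ and $\Sigma_2$. We \emph{combine} them along the joint
by taking their union, identifying the ports matched by $\mu$, and letting
$\sigma(\last(s)):=\first(\nu(s))$ whenever $\nu(s)$ is defined.

\begin{lem}\label{lem:combine}
The combination is a fragment at $t$. Its signature, the number of new crossings,
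and the number of new faces depend only on the joint and can be computed from it
in polynomial time.
\end{lem}

\begin{proof}
Matched ports lie on different edges, since $E_{t_1}$ and $E_{t_2}$ are disjoint.
The conditions on $\nu$ translate into the conditions on $\sigma$, so we obtain a
fragment. It has $|\mu|$ new crossings, and its fans correspond to the chains of
$\nu$. Under the new map $\alpha\sigma$, the run of $s$ is followed by the run of
$\nu\tau(s)$ whenever the latter is defined. Hence the new faces correspond to the
cycles of $\nu\tau$, and the new runs to the chains of $\nu\tau$. A chain of
$\nu\tau$ from $s$ to $s'$ says that the new permutation maps the $\nu$-chain that
begins with $s$ to the $\nu$-chain that ends with $\tau(s')$.
\end{proof}

There are too many joints to try them all. We shall compute a short list of joints
that suffices for an optimal drawing. For the analysis, suppose that
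$\crn(G,F)\le k$, and fix an optimal planarization $P$ of $(G,F)$.

We observe that $P$ is 2-connected. It arises from a subdivision of $G$ by
identifying subdivision vertices, so it is 2-edge-connected and no vertex of $G$
separates it. If a crossing $x$ separated $P$, then $P-x$ would have two
components, each joined to $x$ by two edges. Each component can be embedded with
its two loose edges in the outer face. Reflecting one of them if necessary, we can
connect the four loose edges without a crossing in any prescribed pairing. Thus
undoing the identification at $x$ would leave a planar graph, contrary to the
optimality of $P$.

Consider an embedding of $P$ in the sphere, with rotation system $\sigma$. For a
node $t$, let $P_t$ be the subgraph formed by the segments of the edges in $E_t$.
Let $\sigma_t$ be the restriction of $\sigma$ to the darts $d$ such that both $d$
and $\sigma(d)$ belong to $P_t$. Then $(P_t,\sigma_t)$ is a fragment at $t$, whose
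ports are the crossings of $P$ with exactly one edge in $E_t$. We call it the
\emph{true fragment}. At an inner node, the true fragment is the combination of
the true fragments of the children along the \emph{true joint}. In this joint,
$\mu$ matches the ports that are the same vertex of $P$, and $\nu(s)=s'$ if
$\sigma(\last(s))=\first(s')$.

The run of a fan $s$ of a true fragment $(P_t,\sigma_t)$ traverses a maximal path
of edges of $P_t$ on the boundary cycle of a face of $P$. We draw an \emph{arc}
$\gamma_s$ inside this face, closely following the path. It \emph{departs} from
one end of the path immediately before the dart $\first(s)$ in the rotation, and
it \emph{arrives} at the other end immediately after the dart $\last(\tau(s))$.
The two ends are distinct, because the boundary cycle has an edge outside $P_t$.
Different runs follow different sides of edges. So the arcs meet each other and
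$P$ only in their ends. This remains true if we draw the arcs for two siblings
$t_1,t_2$ at the same time.

\begin{lem}\label{lem:fans}
The embedding of $P$ can be chosen such that, for every node $t$, the true
fragment at $t$ has at most $6(|X_t|+k)$ fans.
\end{lem}

\begin{proof}
Choose an embedding that minimizes the total number of fans over all nodes. Fix a
node $t$ other than the root, which has no fans. Color the edges of $P_t$ red and
the others blue. The number $N$ of fans at $t$ is half the number of color changes
in the rotations of $P$. Let $M$ be the plane graph formed by the $N$ arcs. Its
vertices are the $z\le|X_t|+k$ open vertices. It has no loops, and its degrees are
positive and even. Between two consecutive arc ends at a vertex lies a maximal
monochromatic interval of darts of $P$.

Suppose that $N>6z$. Call a face of $M$ a \emph{lens} if it is an open disk
bounded by two arcs. Every other face has at least three sides of arcs on its
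boundary. Let $f$ be the number of faces of $M$. If no arc bordered two lenses,
there would be at most $N/2$ lenses, so $2N\ge3f-N/2$. With $z-N+f\ge2$ this would
give $N\le6z$. Hence there are two lenses with a common arc. As $N>2$, they are
bounded by three distinct arcs with the same ends $x,y$.

The portions of $P$ inside the two lenses are attached to the rest of $P$ only at
$x$ and $y$. Exchanging them, without reflection, gives another embedding of $P$.
Only the rotations at $x$ and $y$ are affected. At each of these two vertices,
four consecutive maximal monochromatic intervals $I_0,I_1,I_2,I_3$ are rearranged
into the order $I_0,I_2,I_1,I_3$. So the number of fans at $t$ decreases.

Consider any other node $t'$. The edge sets of $P_t$ and $P_{t'}$ are nested or
disjoint, so the edge set of $P_{t'}$ or its complement is monochromatic. Call
this monochromatic set $C$. The number of fans at $t'$ is half the number of
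changes between $C$ and its complement in the rotations. Consider $x$ or $y$.
Reading the rotation backwards if necessary, we may assume that $C$ avoids $I_0$
and $I_2$. Let $\varepsilon_1,\varepsilon_2,\varepsilon_3\in\{0,1\}$ indicate
whether the first dart of $I_1$, the last dart of $I_1$, and the first dart of
$I_3$ belong to edges of $C$. The three junctions between the intervals contribute
$\varepsilon_1+\varepsilon_2+\varepsilon_3$ changes before the exchange and
$\varepsilon_1+|\varepsilon_2-\varepsilon_3|$ changes after it. So the number of
fans at $t'$ does not increase. This contradicts the choice of the embedding.
\end{proof}

We fix such an embedding. The next lemma is the step that saves the factor
$\log(k+w)$ in the exponent.

\begin{lem}\label{lem:list}
For every inner node $t$ we can compute in time $2^{O(k+w)}$, without knowing $P$,
a list of $2^{O(k+w)}$ joints at $t$, each with $O(k+w)$ fans, that contains the
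true joint up to a renaming of its fans.
\end{lem}

\begin{proof}
We encode the true joint by a small plane graph $M$. Take a subdivision of the
guide $T_t$ in $G$, and consider the subgraph of $P$ formed by the segments of its
edges. Suppress all vertices that are neither vertices of $T_t$ nor crossings of
$P$. They have degree $2$ and are not in $Y_t$. At most $2|Y_t|+2k$ edges remain,
possibly including loops, and we call them \emph{guide edges}. Let $M$ consist of
the guide edges and the arcs $\gamma_s$ for all fans $s$ of the true fragments at
$t_1$ and $t_2$. The arcs end in vertices of $Y_t$ and in crossings of $P$. By
Lemma~\ref{lem:fans}, $M$ is a plane graph with at most $N:=14(2w+2+k)$ edges.

We annotate each dart of $M$ with a constant amount of information. A dart of an
arc $\gamma_s$ is marked as such, and it records whether it is the departure or
the arrival, to which child $s$ belongs, and whether $\nu(s)$ is defined. A dart
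of a guide edge gets the mark $0$ if it is at a vertex of $T_t$. At a crossing of
$P$ it gets the mark $1$ or $2$, according to which of the two crossing edges it
belongs to.

Now forget the names of all vertices and edges. The annotated rotation system
still determines the true joint except for its labels:
\begin{itemize}
\item The fans correspond to the arcs, and we know to which child each belongs.
\item Two fans are in the same site of the joint exactly if their arcs depart from
the same vertex. The site is labeled exactly if this vertex has a dart with mark
$0$. An unlabeled site comes from a pair in $\mu$ exactly if it contains fans of
both children.
\item The arrival of $\gamma_s$ is preceded, among the arc ends at its vertex, by
the departure of $\gamma_{\tau(s)}$.
\item If $\nu(s)$ is defined, then the departure of $\gamma_s$ is followed, among
the departures at its vertex, by the departure of $\gamma_{\nu(s)}$.
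\end{itemize}
To recover the labels, concatenate guide edges whose darts meet at a vertex and
both have mark $1$ or both have mark $2$. This produces a tree $T'$ on the
vertices that have a dart with mark $0$. The forgotten names form an isomorphism
from $T'$ to $T_t$, and this isomorphism determines the labels.

An isomorphism onto $T_t$ is specified by the preimage of a fixed root and,
proceeding downwards, by a bijection between the children of each vertex and the
children of its preimage. Since $T_t$ has at most $4w+4$ vertices and weight at
most $60k$, the number of these choices is at most
\[
|V^{T_t}|\cdot\prod_{v\in V^{T_t}}\deg_{T_t}(v)!
\;\le\;(4w+4)\cdot720^{4w+4}\cdot2^{60k}\;=\;2^{O(k+w)}.
\]

The algorithm runs through the list of Fact~\ref{fact:maps} and through all
$2^{O(N)}$ annotations. Whenever the guide edges yield a tree $T'$ with
$|V^{T_t}|$ vertices, it runs through all isomorphisms from $T'$ to $T_t$. It
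decodes each choice by the rules above and keeps the result if it is a joint at
$t$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tw}]
After applying Lemma~\ref{lem:guides}, we compute a table of fragments for every
node, from the leaves to the root. At a leaf $e$ we list all fragments with at
most $k$ ports. Both endpoints of $e$ are open, and there are three choices for
$\sigma$ at each port, so the number of these fragments is $2^{O(k)}$.

At an inner node we go through the joints listed by Lemma~\ref{lem:list}. For each
joint we take all pairs of entries of the children's tables whose signatures are
isomorphic to $\Sigma_1$ and $\Sigma_2$, and combine them using one arbitrary pair
of isomorphisms. For each isomorphism type of signature and each number $c\le k$
of crossings, we keep one resulting fragment with the largest number of faces.

An entry is not stored as a graph. We store its signature, its numbers of
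crossings and faces, the joint, the two isomorphisms, and pointers to the two
entries it was combined from. By Lemma~\ref{lem:combine}, this is all we need to
continue. Each table has $2^{O(k+w)}$ entries and is computed in time
$2^{O(k+w)}$, and there are fewer than $2|E^G|$ nodes.

At the root, a fragment with empty signature is a crossing graph of $(G,F)$ with a
rotation system. If it has $c$ crossings, then it has $|V^G|+c$ vertices and
$|E^G|+2c$ edges. We call it \emph{accepting} if it has $|E^G|-|V^G|+c+2$ faces.
By \eqref{eq:euler}, this is the largest possible number, and an accepting
fragment is a planarization. We select an accepting entry with the fewest
crossings, and reject if there is none.

It remains to show that the optimum is found if $\crn(G,F)\le k$. We claim that
every table has an entry with the same signature as the true fragment, up to
isomorphism, with the same number of crossings, and with at least as many faces.
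At a leaf, the true fragment itself is listed. At an inner node, such entries for
the two children are combined along the true joint, by Lemma~\ref{lem:list}, and
the claim follows from Lemma~\ref{lem:combine}. At the root, the true fragment is
accepting. So the table has an accepting entry with $\crn(G,F)$ crossings.

To write down the planarization, we follow the pointers from the selected entry.
This picks one entry at every node, and the entries at the leaves tell us how often
each edge is subdivided. We then go up the tree again and use the stored
isomorphisms and joints to maintain, for each unlabeled site, the subdivision
vertex it stands for. The matchings $\mu$ then tell us which subdivision vertices
to identify. This takes time $(k+w)^{O(1)}$ per node.
\end{proof}

This completes the proof of Theorem~\ref{theo:main}.

\subsection*{Computing an Optimal Drawing}
Theorem~\ref{theo:main} provides one algorithm for all $k$, and its output is an
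optimal planarization of size at most $|G|+3k$. A plane embedding of this graph
can be computed in linear time \cite{ht74}. It is a drawing of $G$ with
$\crn(G,F)$ crossings, none of them on an edge of $F$. A simple graph with $n$
vertices and more than $3n+k$ edges has crossing number greater than $k$ and can
be rejected at once. Thus we obtain:

\begin{cor}
Given a simple graph $G$ with $n$ vertices and an integer $k\ge0$, one can decide
in deterministic time $2^{O(k)}\cdot n$ whether $\crn(G)\le k$ and, if so, compute
a drawing of $G$ with exactly $\crn(G)$ crossings.
\end{cor}

\section{Conclusions}
The crossing number problem can be solved in time single-exponential in $k$ and
linear in the size of the graph. In particular, it can be solved in polynomial
time for $k=O(\log n)$, where the previous bound required
$k=O(\log n/\log\log n)$. The base of our exponential is far too large for
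practical use, and it would be interesting to bring it down to a moderate value.

We do not know whether time $2^{o(k)}\cdot n^{O(1)}$ is possible. Our method meets
a linear bound in two places: the slabs have $\Theta(k)$ levels, and a fragment
may have $\Theta(k)$ ports. Another question is whether the bound
$2^{O(k)}\cdot n$ holds for drawings on a fixed surface other than the sphere.
This would at least require a substitute for Lemma~\ref{lem:glue}, which is
specific to planarity.

\renewcommand{\thesection}{A}
\setcounter{theo}{0}
\section*{Appendix A: Computing a Spanning Tree of Small Weight}
We say that two partitions of a set $X$ \emph{fit} if their finest common
coarsening is $\{X\}$.

\begin{theo}[Bodlaender, Cygan, Kratsch, Nederlof \cite{bckn15}]\label{theo:rank}
Given a family $\mathcal A$ of partitions of a non-empty set $X$, one can compute
in time $2^{O(|X|)}\cdot|\mathcal A|$ a subfamily $\mathcal A'$ with at most
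$2^{|X|-1}$ members such that every partition of $X$ that fits a member of
$\mathcal A$ also fits a member of $\mathcal A'$.
\end{theo}

\begin{lem}
Given a simple 3-connected graph $J$ with $\tw(J)\le w$, in time
$2^{O(k+w)}\cdot|J|$ one can find a spanning tree of $J$ of weight at most $60k$
or determine that there is none.
\end{lem}

\begin{proof}
We identify an edge set with the spanning subgraph it defines. A \emph{solution}
is a connected spanning subgraph of weight at most $60k$. Since $g$ is
non-decreasing, it suffices to find a solution and to take a spanning tree of it.
Compute a branch decomposition of $J$ with $|Y_t|\le2w+2$ for all inner nodes. The
symbols $E_t$ and $X_t$ now refer to this decomposition.

Let $t$ be a node other than the root. Call $R\subseteq E_t$ \emph{admissible} if
it has weight at most $60k$ and connects every vertex incident with $E_t$ to some
vertex of $X_t$. The components of $R$ induce a partition $\pi(R)$ of $X_t$. The
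\emph{record} of $R$ consists of its weight and the degrees in $R$ of the vertices
of $X_t$. As $g(\delta)\ge\delta-6$, these degrees sum to at most $6|X_t|+60k$. So
there are $2^{O(k+w)}$ possible records.

We work from the leaves to the root. At a leaf, the candidates are its admissible
subsets. At an inner node other than the root, they are the admissible unions of
two sets kept at the children. For each record, we apply Theorem~\ref{theo:rank}
to the partitions of the candidates with this record and keep one candidate for
each selected partition. At the root we check whether some union of two kept sets
is a solution. Sets are represented by pointers to their two constituents. The
records and partitions of the constituents determine everything we need to know
about their union, so each node takes time $2^{O(k+w)}$.

We claim that for every solution $R^*$ and every node $t$ other than the root,
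some set $R$ kept at $t$ makes $(R^*\setminus E_t)\cup R$ a solution. The
intersection of a solution with $E_t$ is admissible. If $t$ is an inner node, we
first apply the claim inductively to $t_1$ and then to $t_2$. Thus we may assume
that $R^*\cap E_t$ is a candidate. Its partition fits the partition $\pi'$ of
$X_t$ induced by the components of $R^*\setminus E_t$. Hence some set $R$ with the
same record is kept such that $\pi(R)$ fits $\pi'$. Then $(R^*\setminus E_t)\cup R$
is connected and has the same weight as $R^*$, which proves the claim. Applying it
to the two children of the root in turn shows that a solution is found whenever
one exists.
\end{proof}

\end{document}
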